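# Extremal laws and scaling limits for complex symmetric Gaussian matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** The complex symmetric Gaussian ensemble, or class AI†, consists of $n\times n$ matrices $M=M^T$ with otherwise independent complex Gaussian entries. We prove that its spectral radius has a Gumbel limit and that its outermost eigenvalues become a Poisson process. The same formulas give the bulk and edge scaling limits of all correlation functions. The bulk pair correlation is found in closed form, and it shows that the local statistics differ from those of the Ginibre ensembles.

## 1. Introduction

Away from the real axis, the three ensembles of Ginibre (1965) share the same local eigenvalue statistics. Imposing the symmetry $M=M^T$ is believed to change them. Numerical work of Jaiswal, Pandey and Prakash (2019) and of Hamazaki, Kawabata, Kura and Ueda (2020) led to the conjecture that there are three bulk universality classes of non-Hermitian matrices: the Ginibre class, the complex symmetric class AI†, and the complex self-dual class AII†.

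The basic model of class AI† is the $n\times n$ complex symmetric matrix $M$ whose entries on and above the diagonal have joint density
$$2^{-n}\pi^{-n(n+1)/2}e^{-\|M\|^2/2},$$
where $\|\cdot\|$ is the Hilbert–Schmidt norm. Thus $\mathbb E|M_{ij}|^2=1+\delta_{ij}$. Unitary conjugation destroys the symmetry, so Ginibre's calculation does not apply, and no correlation kernel is known.

Averages of characteristic polynomials were computed by Akemann, Aygün, Kieburg and Päßler (2025), Forrester (2025), and Kulkarni, Kawabata and Ryu (2025). Akemann, Fyodorov and Savin (2025) found the mean eigenvalue density and its edge limit. To our knowledge there has been no limit theorem for the extreme eigenvalues, and no rigorous scaling limit beyond the one-point function. We supply both.

**Theorem 1.1.** *Let $R_n$ be the spectral radius of $M$, and let $\gamma_n=\log\big(n/(4\log n)\big)$. For every real $r$,*
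$$\mathbb P\Big(\sqrt{2\gamma_n}\,\big(R_n-\sqrt n-\sqrt{\gamma_n/2}\big)\le r\Big)\longrightarrow e^{-e^{-r}}.$$

For the complex and real Ginibre ensembles the Gumbel law is due to Rider (2003) and to Rider and Sinclair (2014). Cipolloni, Erdős and Xu (2023) extended it to complex matrices with i.i.d. entries. In those models $R_n-\sqrt n\sim\frac12\sqrt{\log n}$. Here the excess is larger by a factor $\sqrt2$.

Our strategy comes from Rider and Sinclair. They observed that on the Gumbel scale one needs no limiting kernel. Correlations matter only in a shrinking neighborhood of the diagonal, where a rough bound suffices, and so only the trace survives. The next theorem establishes this mechanism for the $k$-point correlation functions $\rho_{n,k}$ of the eigenvalues of $M$. Throughout, $\tau=\sqrt{\log n}$.

**Theorem 1.2.** *Fix $k$ and write $|z_i|^2=n+t_i\sqrt n$. Uniformly over $t_1,\dots,t_k\in[\tau,4\tau]$, for large $n$,*
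$$\rho_{n,k}(z)\le(\log n)^{C_k}\prod_ie^{-t_i^2/4}.\tag{1.1}$$
*If also $|z_i-z_j|\ge n^{1/10}$ for all $i\ne j$, then, uniformly,*
$$\rho_{n,k}(z)=(1+o(1))\prod_i\frac{e^{-t_i^2/4}}{2\sqrt2\,\pi}.\tag{1.2}$$
*The expected number of eigenvalues with $|z|^2>n+4\tau\sqrt n$ tends to zero.*

To deduce Theorem 1.1, use the coordinates
$$z=\Big(\sqrt n+\sqrt{\gamma_n/2}+r/\sqrt{2\gamma_n}\Big)e^{i\theta}.\tag{1.3}$$
For $t\in[\tau,4\tau]$ we have $t^2/4=\gamma_n/2+r+r^2/(2\gamma_n)+o(1)$, and the area element is $(1+o(1))\sqrt{n/(2\gamma_n)}\,dr\,d\theta$. For bounded $r_i$, (1.2) therefore says that the rescaled correlation function is asymptotic to $\prod_i e^{-r_i}/(2\pi)$.

The configurations excluded from (1.2) have $(r,\theta)$-measure $O(n^{-2/5})$, so by (1.1) they contribute $o(1)$. Hence all joint factorial moments of counts in bounded sets converge to those of a Poisson process. Moreover, the expected number of points with $r>r_0$ is at most $e^{-r_0}+o(1)$. This proves Theorem 1.1 and the following.

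**Corollary 1.3.** *In the coordinates (1.3), the eigenvalues converge in finite-dimensional distributions to the Poisson process on $\mathbb R\times[0,2\pi)$ with intensity $e^{-r}/(2\pi)$.*

The formulas behind Theorem 1.2 also work inside the spectrum.

**Theorem 1.4.** *For every $k$ and all distinct $w_1,\dots,w_k$,*
$$\begin{aligned}\rho_{n,k}(\zeta\sqrt n+w_1,\dots,\zeta\sqrt n+w_k)&\to\rho_k^{\rm bulk}(w)&&(|\zeta|<1),\\ \rho_{n,k}\big(\zeta(\sqrt n+w_1),\dots,\zeta(\sqrt n+w_k)\big)&\to\rho_k^{\rm edge}(w)&&(|\zeta|=1),\end{aligned}$$
*and the convergence is bounded on bounded sets. The limits do not depend on $\zeta$ and are given by (4.1) and (4.2). We have $\rho_1^{\rm bulk}=1/\pi$. With $h=|w_1-w_2|^2/2$ and $E_1(h)=\int_1^\infty e^{-hu}\,du/u$,*
$$\pi^2\rho_2^{\rm bulk}=\frac34-\frac{1-(1+2h-h^2)e^{-2h}}{4h^2}+\frac{h\cosh h+\sinh h}{2}\,E_1(h).\tag{1.4}$$

At distance $d=|w_1-w_2|$, the right side of (1.4) is asymptotic to $d^2\log(1/d)$ as $d\to0$, and equals $1-8d^{-6}+O(d^{-8})$ as $d\to\infty$. The Ginibre answer is $1-e^{-d^2}$, so the two classes are indeed different.

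The logarithmic repulsion was predicted from small matrices in the 2019 and 2020 papers above. We also recall physics announcements that relate the joint density to Calogero scattering states and obtain pair correlations by replica methods. We have not been able to compare with them, so for (1.4) we claim the proof but not priority for the formula.

Two ingredients have clear antecedents. Splitting off an invariant subspace goes back to Edelman, Kostlan and Shub (1994), and Maltsev and Osman (2024) combined it with a duality for determinants. For scalar shifts, the duality we use appears in the papers on characteristic polynomials cited above. What makes the near-diagonal bound (1.1) possible is a positivity argument, Lemma 3.2, which compares an oscillatory integral with a Gaussian one without taking absolute values.

Section 2 derives the finite-$n$ formulas. Theorem 1.2 is proved in Section 3 and Theorem 1.4 in Section 4. Section 5 records some checks and open questions.

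## 2. Determinants

Fix $k$, let $n\ge2k+2$, and set $m=n-2k$. Constants $C,c>0$ may depend on $k$. Integrals over complex variables use Lebesgue measure on the independent entries.

Given distinct $z_1,\dots,z_k$ and a strictly upper triangular $k\times k$ matrix $N$, put $T=\operatorname{diag}(z)+N$. For each $s\in\mathbb C^k$ there is exactly one symmetric matrix $S$ with diagonal $s$ such that $ST$ is symmetric. Indeed, the condition reads
$$(z_i-z_j)S_{ij}=\sum_{l<j}S_{il}N_{lj}-\sum_{l<i}N_{li}S_{lj},\qquad i<j,\tag{2.1}$$
and is solved by induction on $i+j$. This $S$ is invertible for almost every $s$. When $S^*S<I$, define
$$\Gamma=(I-S\bar S)^{1/2},\qquad L=\Gamma T^T\Gamma,\qquad b_i=S^{-1}(L-z_i).$$
The $b_i$ are symmetric, because $LS=\Gamma(ST)\Gamma^T$ is.

**Proposition 2.1.** *Let $G$ be the ensemble of size $n-k$, and put*
$$\mathcal W=\det(I-S^*S)^{(m-1)/2}e^{-\|T\|^2+\|ST\|^2/2},$$
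$$\mathcal D=|\det S|^{2k}\,\mathbb E\prod_{i=1}^k\big|\det\big(G-(b_i\oplus z_iI_m)\big)\big|^2.$$
*Then*
$$\rho_{n,k}(z)=C_{n,k}\iint_{S^*S<I}\mathcal W\,\mathcal D\;ds\,dN,\tag{2.2}$$
*where $C_{n,k}\sim\kappa_k\,n^{k(k+1)}/(n!)^k$ and $\kappa_k=(4\pi)^{-k}\pi^{-k(k+1)/2}$.*

*Proof.* Almost surely $M$ has simple spectrum. Its $k$-element sets of eigenvalues then correspond to its $k$-dimensional invariant subspaces. The eigenvectors form an orthogonal basis for the bilinear form $v^Tv'$, so this form is nondegenerate on each such subspace.

We count these subspaces by the Kac–Rice formula [Azaïs and Wschebor (2009), Chapter 6] on the Grassmannian, whose volume is $\pi^{k(n-k)}\prod_{j=1}^k(j-1)!/(n-j)!$. Let $U=(U_1,U_2)$ be unitary, where $U_1$ has $k$ columns. The range of $U_1+U_2Y$ is invariant exactly when
$$U_2^*MU_1+M'Y-YT-Y(U_1^*MU_2)Y=0,$$
where $M'=U_2^*MU_2$ and, for now, $T=U_1^*MU_1$. At $Y=0$ the real Jacobian is $\prod_i|\det(M'-z_i)|^2$, with $z_i$ the eigenvalues of $T$. The Kac–Rice integrand is the density of $U_2^*MU_1$ at zero times the conditional mean of this Jacobian and the test function.

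For Haar distributed $U$, the matrix $S=U_1^TU_1$ has density $c_{n,k}\det(I-S^*S)^{(m-1)/2}$ on the symmetric matrices with $S^*S<I$ [Friedman and Mello (1985); Forrester (2006)]. Rescaling $S$ by $\sqrt n$ shows that $c_{n,k}\sim2^{-k}(n/\pi)^{k(k+1)/2}$. We may choose $U_2$ so that
$$\Sigma:=U^TU=\begin{pmatrix}S&\Gamma\\ \bar\Gamma&-\bar S\end{pmatrix}\oplus I_m.$$
To see this, multiply $U_2$ by a unitary matrix to put the first $k$ columns of $\Sigma$ in this form. Symmetry and unitarity determine the rest, except for a symmetric unitary $m\times m$ corner. A second multiplication turns that corner into $I_m$.

The matrix $U^TMU=\begin{pmatrix}A&B^T\\B&G\end{pmatrix}$ has the law of $M$, and $U^*MU=\bar\Sigma\,U^TMU$. With $D=(-S)\oplus I_m$, it follows that $U_2^*MU_1=\binom{\Gamma A}{0}+DB$. This vanishes exactly when $B=\binom{\bar\Gamma T}{0}$ with $T=S^{-1}A$. Given $A$, its density at zero is thus
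$$\pi^{-k(n-k)}|\det S|^{-2k}e^{-\|T\|^2+\|A\|^2}.$$
On that event $M'=(L\oplus0)+DG$, so $M'-z_i=D\big(G-(b_i\oplus z_iI_m)\big)$. Hence, for symmetric $f\ge0$,
$$\int f\rho_{n,k}=\frac{c_{n,k}}{2^k\pi^{k(k+1)/2}}\prod_{j=1}^k\frac{j!}{(n-j)!}\iint f(\operatorname{spec}T)\,\mathcal W\mathcal D\,\frac{dA\,dS}{|\det S|^{2k}}.$$

The substitution $A=ST$ turns the last measure into $\delta(ST-T^TS)\,dT\,dS$. Here $\delta$ is the Dirac mass in the entries above the diagonal, which is well defined because the constraint is a submersion for invertible $S$. Both measure and integrand are invariant under $(S,T)\mapsto(V^TSV,V^*TV)$ for unitary $V$.

The Schur integration formula therefore lets us take $T$ triangular, with its eigenvalues in any order. It replaces $dT$ by
$$\frac{\pi^{k(k-1)/2}}{\prod_{j\le k}j!}\prod_{i<j}|z_i-z_j|^2\,dz\,dN.$$
By (2.1), integrating $\delta$ over the off-diagonal entries of $S$ cancels the Vandermonde factor. This gives (2.2) with $C_{n,k}=c_{n,k}(2\pi)^{-k}/\prod_{j=1}^k(n-j)!$. ∎

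### 2.1. From determinants to Pfaffians

Let $X$ be the $2k\times2k$ matrix made of independent blocks $x_{ij}=\begin{pmatrix}\alpha&\beta\\-\bar\beta&\bar\alpha\end{pmatrix}$, with $\alpha,\beta$ independent standard complex Gaussians. Write $|x_{ij}|^2=|\alpha|^2+|\beta|^2$. Let $\epsilon=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$ and $J=\epsilon\oplus\dots\oplus\epsilon$. Then
$$\bar X=JXJ^{-1},\qquad\mathbb E\,X_{ac}X_{bd}=J_{ab}J_{cd}.\tag{2.3}$$

Call a polynomial in $X$ *of positive type* if it is a finite sum of terms $v^*X^{\otimes d}v$. Products of such polynomials are of positive type. Their expectations are nonnegative, since by (2.3) and Wick's formula $\mathbb EX^{\otimes d}$ is a sum, over pairings, of matrices $uu^T$ with $u$ real.

For symmetric $q\times q$ matrices $B_1,\dots,B_k$, put $\mathbf B=\bigoplus_i\epsilon\otimes B_i$, $\hat B=\bigoplus_iI_2\otimes B_i$ and $\mathbf X=X\otimes I_q$. Define
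$$\mathcal P_B(X)=\operatorname{Pf}\begin{pmatrix}\mathbf B&i\mathbf X\\-i\mathbf X^T&\bar{\mathbf B}\end{pmatrix}.$$

**Proposition 2.2.** *If $G$ is the ensemble of size $q$, then*
$$\mathbb E\prod_i|\det(G-B_i)|^2=\mathbb E\,\mathcal P_B(X).$$
*The polynomial $\mathcal P_B$ is of positive type, $\mathcal P_{B\oplus B'}=\mathcal P_B\mathcal P_{B'}$, and*
$$\mathcal P_B(X)^2=\det\begin{pmatrix}\hat B&\mathbf X\\-\mathbf X^*&\hat B^*\end{pmatrix}.\tag{2.4}$$

*Proof.* For symmetric $C$ we have $\operatorname{Pf}(\epsilon\otimes C)=\pm\det C$, with a sign depending only on $q$. Also $-G$ has the law of $G$. The left side of the first identity is thus the mean of the Berezin integral of
$$\exp\Big(\tfrac12\theta^T(\mathbf B+J\otimes G)\theta+\tfrac12\eta^T(\bar{\mathbf B}+J\otimes\bar G)\eta\Big)$$
over anticommuting variables $\theta_{al},\eta_{al}$, with $a\le2k$ and $l\le q$. Put $y_{ac}=\sum_l\theta_{al}\eta_{cl}$. Averaging the factor that involves $G$ gives
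$$\exp\Big(-\tfrac12\sum J_{ab}J_{cd}\,y_{ac}y_{bd}\Big)=\mathbb E\exp\Big(i\sum X_{ac}y_{ac}\Big).$$
Integrating out $\theta$ and $\eta$ now yields $\mathbb E\,\mathcal P_B(X)$.

The expansion of the Pfaffian of a sum gives
$$\mathcal P_B(X)=\sum_{|I|=|I'|\text{ even}}\omega_I\,\bar\omega_{I'}\det\mathbf X_{I,I'},\qquad\omega_I=\pm\operatorname{Pf}\mathbf B_{I^c},\tag{2.5}$$
where the sign depends only on $I$. Exterior powers are restrictions of tensor powers, so (2.5) is of positive type. A Schur complement and (2.3) give (2.4). Multiplicativity follows from (2.4) and $\mathcal P_B(0)=\prod_i|\det B_i|^2$. ∎

Thus the Pfaffian in $\mathcal D$ splits into a high power and a factor of fixed size:
$$\mathcal D=\mathbb E\big[F(X)^m\mathcal Q(X)\big],\qquad F=\mathcal P_{(z_1,\dots,z_k)},\qquad\mathcal Q(X;S,L,z)=|\det S|^{2k}\mathcal P_b(X).\tag{2.6}$$
By (2.4), for nonzero $z_i$,
$$F^2=\prod_i|z_i|^4\det(I+\Xi),\qquad\Xi=(\hat z^*)^{-1}X^*\hat z^{-1}X,\qquad\operatorname{tr}\Xi=2\sum_{i,j}\frac{|x_{ij}|^2}{z_i\bar z_j}.\tag{2.7}$$

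We also need the size of $\mathcal Q$. Each nonzero $\omega_I$ is, up to sign, a product of one minor from each $b_i$. A minor of $b_i$ of size $k-d$, multiplied by $\det S$, is up to sign a maximal minor of the $k\times2k$ matrix $(L-z_i\mid S)$ that uses $d$ columns of $S$. Let $\mu_{i,d}$ be the largest modulus of such a minor. Then (2.5) gives three facts.

* **(Q1)** The coefficients of $\mathcal Q$ are polynomials in the entries of $S$ and the $L-z_i$, and their conjugates.
* **(Q2)** $\mathcal Q$ is unchanged by $(X,S)\mapsto(X/\sigma,\sigma S)$ for $\sigma>0$.
* **(Q3)** $\mathcal Q$ is even and $\mathcal Q(0)=\prod_i\mu_{i,0}^2$. Its coefficients of degree $2d$ are bounded by $C\sum_{d_1+\dots+d_k=d}\prod_i\mu_{i,d_i}^2$.

## 3. Outer points

Put $m'=m-1$ and $Y=T^*(I-S^*S)T/m'$, and define
$$\mathcal E=\tfrac12\|N\|^2+\tfrac{m'}2\operatorname{tr}(Y-I-\log Y)\ge0,\qquad\widetilde{\mathcal D}=\mathcal D\prod_i|z_i|^{-2m}.$$
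Since $\det(I-S^*S)=m'^k\det Y/\prod_i|z_i|^2$, formula (2.2) becomes
$$\rho_{n,k}=\Lambda_n\iint_{S^*S<I}e^{-\mathcal E}\,\widetilde{\mathcal D}\,ds\,dN,\qquad\Lambda_n=C_{n,k}\prod_i\Big(\frac{m'}e\Big)^{m'/2}|z_i|^{m+1}e^{-|z_i|^2/2}.\tag{3.1}$$
Two lemmas control the factors in (3.1).

**Lemma 3.1.** *Uniformly for $|t_i|\le4\tau$,*
$$\Lambda_n\sim\kappa_k(2\pi)^{-k/2}n^{k/2-k^2}\prod_ie^{-t_i^2/4},\tag{3.2}$$
$$\|N\|+\sqrt n\,\|S\|^2\le C\big(1+\max_i|t_i|+\sqrt{\mathcal E}\big).\tag{3.3}$$

**Lemma 3.2.** *Let $\phi$ be of positive type, let $p$ be a positive integer, and set $a=p+2k$. Suppose $0<\varepsilon\le1$ and $2a(1+\varepsilon)<\min_i|z_i|^2$. With $\Psi(x)=\mathbb E[e^{x\operatorname{tr}\Xi}\phi(X)]$,*
$$0\le\Psi(a)-\mathbb E\big[\det(I+\Xi)^p\phi(X)\big]\le\frac{C}{a\varepsilon^2}\,\Psi\big(a(1+\varepsilon)\big).$$

*Proof of Lemma 3.1.* Stirling's formula gives (3.2). For (3.3), note that
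$$\mathcal E\ge\tfrac12\|N\|^2+cn\min(\|Y-I\|,1)^2.$$
If $\|N\|>\sqrt n/2$ or $\|Y-I\|>1$, the claim follows from $\|S\|^2\le k$. Otherwise $\|T^{-1}\|\le C/\sqrt n$, and the identity $T^*S^*ST=(T^*T-m')-m'(Y-I)$ gives
$$\sqrt n\,\|S\|^2\le C\big(1+\max_i|t_i|+\|N\|+\sqrt n\,\|Y-I\|\big).\qquad∎$$

*Proof of Lemma 3.2.* Let $s_\lambda$ be the Schur function of a partition $\lambda$, and let $H_\lambda$ be its product of hook lengths. We use the identities [Macdonald (1995), Chapter I]
$$\det(I+\Xi)^p=\sum_\lambda\prod_{(i,j)\in\lambda}(p+i-j)\,\frac{s_\lambda(\Xi)}{H_\lambda},\qquad\frac{(\operatorname{tr}\Xi)^d}{d!}=\sum_{|\lambda|=d}\frac{s_\lambda(\Xi)}{H_\lambda}.$$
Only partitions with at most $2k$ rows occur. For $|\lambda|=d$, the product over boxes lies between $a^d\big(1-d(d+2k)/a\big)$ and $a^d$. This includes the case $\lambda_1>p$, where the product is zero.

Next we show that $s_\lambda(\Xi)$ is of positive type. Let $\Pi_\lambda$ be the orthogonal projection onto the $\lambda$-isotypic part of $(\mathbb C^{2k})^{\otimes d}$, and put $P=\Pi_\lambda(\hat z^{-1})^{\otimes d}$. Then $s_\lambda(\Xi)$ is a positive multiple of
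$$\operatorname{tr}\big(P^*(X^*)^{\otimes d}PX^{\otimes d}\big)=v^*\big(\bar X^{\otimes d}\otimes X^{\otimes d}\big)v,$$
where $v$ lists the entries of $\bar P$. By (2.3) this has the required form.

Consequently $\mathbb E[s_\lambda(\Xi)\phi]\ge0$ for every $\lambda$. By (2.7) and the hypothesis on $|z_i|$, the exponential series may be integrated term by term. Compare the two expansions termwise and use $d(d+2k)\le C\varepsilon^{-2}(1+\varepsilon)^d$. ∎

*Proof of Theorem 1.2.* We write $\ell_n$ for a fixed power of $\log n$, which may change between occurrences. Until the last step, $t_i\in[\tau,4\tau]$.

*Step 1: a Gaussian integral.* Take $p=\lfloor m/2\rfloor$ and $\phi=\big(F/\prod_i|z_i|^2\big)^{m-2p}\mathcal Q$. Then $\phi$ is of positive type, $\widetilde{\mathcal D}=\mathbb E[\det(I+\Xi)^p\phi]$, and $2a=n+O(1)$.

Put $v_{ij}=\big(1-2a/(z_i\bar z_j)\big)^{-1}$, so that $v_{ji}=\bar v_{ij}$. Regard $\phi$ as a polynomial in the four real coordinates of each $x_{ij}$. Gaussian integration gives
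$$\Psi(a)=\Phi\prod_{i,j}|v_{ij}|^2,\qquad\Phi=\mathbb E\,\phi\big((\sqrt{v_{ij}}\,x_{ij})_{i,j}\big).$$
The identity $|z_i\bar z_j-2a|^2=2a|z_i-z_j|^2+(|z_i|^2-2a)(|z_j|^2-2a)$ shows that
$$|v_{ij}|^2\sim\frac n{|z_i-z_j|^2+t_it_j}.\tag{3.4}$$
In particular $|v_{ij}|\le C\sqrt n/\tau$.

The polynomial $F/\prod_i|z_i|^2$ has constant term one, and its coefficients of degree $2d$ are $O(n^{-d})$. So with $\Theta_i=\sum_{d\ge1}(\sqrt n/\tau)^d\mu_{i,d}^2$, (Q3) yields
$$\Big|\Phi-\prod_i\mu_{i,0}^2\Big|\le C\Big[(1+n^{-1/2})\prod_i(\mu_{i,0}^2+\Theta_i)-\prod_i\mu_{i,0}^2\Big].\tag{3.5}$$
We apply Lemma 3.2 with $\varepsilon=\tau/(2\sqrt n)$. Its error factor is then $O(\tau^{-2})$. The estimates above also hold at $a(1+\varepsilon)$, with each $t_i$ in (3.4) replaced by $t_i-\tau/2$.

*Step 2: localization.* Step 1 gives $\widetilde{\mathcal D}\le n^C(1+\|N\|)^C$ on the whole domain. Let
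$$\Omega=\{\|N\|+\sqrt n\,\|S\|^2\le\log n\}.$$
By (3.3), $\mathcal E\ge c\log^2n$ off $\Omega$. Also $\mathcal E\ge\|N\|^2/2$ and $|s_i|\le1$ everywhere. The complement of $\Omega$ therefore contributes less than any power of $1/n$ to the integral in (3.1). We work on $\Omega$ from now on.

*Step 3: the upper bound.* On $\Omega$ we have $\Gamma=I+O(n^{-1/2}\ell_n)$, and so $L=\operatorname{diag}(z)+O(\ell_n)$. The $j$th column of $L-z_i$ thus has norm at most $|z_i-z_j|+\ell_n$. Hadamard's inequality gives
$$\mu_{i,0}^2+\Theta_i\le\ell_n\prod_j\big(|z_i-z_j|^2+1\big).$$
These factors cancel the denominators in (3.4), so $\widetilde{\mathcal D}\le\Psi(a)\le\ell_nn^{k^2}$. Since $|s_i|\le\|S\|$, the set $\Omega$ has measure at most $\ell_nn^{-k/2}$. Together with (3.2), this proves (1.1).

*Step 4: separated points.* Assume $|z_i-z_j|\ge n^{1/10}$ for $i\neq j$. Put
$$u_i=\sqrt n\,|s_i|^2,\qquad|u|=\sum_iu_i,\qquad\Delta_i=\prod_{j\ne i}|z_i-z_j|,\qquad\delta_n=n^{-1/10}\ell_n.$$
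By (2.1), the off-diagonal entries of $S$ are $O(n^{-1/4}\delta_n)$. Hence $\sqrt n(Y-I)$ has diagonal entries $t_i-u_i+O(\delta_n)$, and its entries above the diagonal have modulus $|N_{ij}|+O(\delta_n)$. Taylor expansion gives
$$\mathcal E=\|N\|^2+\tfrac14\sum_i(u_i-t_i)^2+o(1).\tag{3.6}$$

Likewise $L=T^T-\operatorname{diag}(z_j|s_j|^2)+O(\delta_n)$. In $\det(L-z_i)$, every permutation other than the identity misses a diagonal entry of size at least $n^{1/10}/2$. Thus
$$\mu_{i,0}=\Delta_i\big(u_i+O(\delta_n)\big).$$
Hadamard's inequality gives $\mu_{i,1}\le C\|S\|\Delta_i$, and $\mu_{i,d}\le\delta_n\|S\|^d\Delta_i$ for $d\ge2$. So $\Theta_i\le\Delta_i^2\big(C|u|/\tau+o(1)\big)$. Inserting this into Step 1, we obtain, uniformly on $\Omega$,
$$n^{-k^2}\widetilde{\mathcal D}=\prod_i(u_i/t_i)^2+o(1)\big(1+|u|/\tau\big)^{2k}.\tag{3.7}$$

By (2.1), for large $n$ the set $\Omega$ contains all points with $\|N\|+|u|\le\frac12\log n$. Integrating out the phase of $s_i$ replaces $ds_i$ by $\pi\,du_i/\sqrt n$. Since $t_i\to\infty$, (3.6) and (3.7) show that the integral in (3.1) is asymptotic to
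$$n^{k^2-k/2}\,\pi^{k(k-1)/2}\,(2\pi^{3/2})^k.$$
Multiplying by (3.2) proves (1.2).

*Step 5: the far tail.* Let $k=1$ and $y=|z|^2/n\ge1+4\tau/\sqrt n$. We still have $v_{11}\le C\sqrt n/\tau$, while $\mu_{1,0}\le|z|$ and $\mu_{1,1}\le1$. Lemma 3.2 and (3.5) give $\widetilde{\mathcal D}\le Cn|z|^2$. By (3.1) and Stirling's formula,
$$\rho_{n,1}(z)\le Cn^{3/2}\,y\,e^{-n(y-1-\log y)/2}.$$
The integral of this bound against $\pi n\,dy$ is at most $n^{5/2-4+o(1)}$, which tends to zero. ∎

## 4. Inner points

By rotation invariance we may take $\zeta\in[0,1]$. In the bulk, the limit found below is itself rotation invariant, since it is also the limit at $\zeta=0$.

Write $z_0=\zeta\sqrt n$, $z_i=z_0+w_i$ and $T_0=\operatorname{diag}(w)+N$. Equation (2.1) is the same for $T_0$ as for $T$, and it is linear in $S$. In the limiting formulas, $S$ is determined from $(w,N,s)$ by (2.1), and $s$ ranges over all of $\mathbb C^k$. All bounds below are uniform for bounded $w$.

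### 4.1. The edge

Let $\zeta=1$. We claim that the limit is
$$\begin{aligned}\rho_k^{\rm edge}(w)={}&\frac{\kappa_k\,e^{-\sum_i(\operatorname{Re}w_i)^2}}{(2\pi)^{k/2}\pi^{2k^2}}\iiint e^{-\frac12\|N\|^2-\frac14\|T_0+T_0^*-S^*S\|^2}\\&\times e^{-\sum_{i,j}(w_i+\bar w_j)|x_{ij}|^2-\frac14\operatorname{tr}(X^*X)^2}\,\mathcal Q(X;S,T_0^T-S\bar S,w)\,dX\,ds\,dN.\end{aligned}\tag{4.1}$$

In (3.1) and (2.6), substitute $S=n^{-1/4}S_0$ and $X=n^{1/4}X_0$, and use (Q2). The Jacobian $n^{k^2-k/2}$ cancels the power of $n$ in (3.2). Pointwise,
$$t_i\to2\operatorname{Re}w_i,\qquad\sqrt n(Y-I)\to T_0+T_0^*-S_0^*S_0,$$
$$L-z_i=\Gamma T_0^T\Gamma-S_0\bar S_0-w_i\to T_0^T-S_0\bar S_0-w_i.$$
The density of $X$ is $\pi^{-2k^2}e^{-\operatorname{tr}X^*X/2}$. Expanding $\frac m2\log\det(I+\Xi)$ to second order gives the remaining exponential in (4.1).

It remains to dominate the integrand. By (3.3), $e^{-\mathcal E}\le Ce^{-c\|N\|^2-c\|S_0\|^4}$. By (Q1), $\mathcal Q$ is polynomially bounded in $(N,S_0,X_0)$. With $z_*=\min_i|z_i|$, we have $|\operatorname{tr}\wedge^d\Xi|\le z_*^{-2d}\|\wedge^dX\|^2$, and hence
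$$|\det(I+\Xi)|\le\det(I+X^*X/z_*^2).$$
The eigenvalues of $X_0^*X_0$ come in equal pairs. A pair with value $y$ contributes to the weight at most
$$(1+\sqrt n\,y/z_*^2)^me^{-\sqrt n\,y}\le e^{Cy-c\min(y^2,\sqrt n\,y)}\le Ce^{-y}$$
for large $n$. Since $\|S_0\|$ bounds the diagonal of $S_0$, dominated convergence proves (4.1), with a bound that is uniform even as the $w_i$ approach each other.

### 4.2. The bulk

Let $\zeta<1$ and $\sigma=\sqrt{n-z_0^2}$. Let $dU$ be Haar probability measure on $USp(2k)$, the group of unitary matrices with the block form of $X$, and write $u_{ij}$ for the blocks. We claim that
$$\rho_k^{\rm bulk}(w)=\frac{\kappa_k}{\prod_{j=1}^k(2j-1)!}\iiint e^{-\|T_0\|^2-\frac12\|S\|^2+\sum_{i,j}w_i\bar w_j|u_{ij}|^2}\,\mathcal Q(U;S,T_0^T,w)\,dU\,ds\,dN.\tag{4.2}$$

*The weight.* Substitute $S=S_0/\sigma$ in (2.2). Pointwise, $L-z_i\to T_0^T-w_i$ and
$$e^{\sum|z_i|^2}\,\mathcal W\to e^{-\|N\|^2-\|S_0\|^2/2}.\tag{4.3}$$
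To dominate this, put $g=\prod_i|z_i|^{2/k}$. Since $|z_i|=z_0+O(1)$, we have $kg=\sum_i|z_i|^2+O(1)$. The arithmetic–geometric mean inequality gives
$$\|T\|^2-\|ST\|^2\ge kg\det(I-S^*S)^{1/k}\ge kg+g\log\det(I-S^*S).$$
As $m-1-g\ge cn$, the left side of (4.3) is at most $Ce^{-\|N\|^2/2-c\|S_0\|^2}$. By (Q1) and (Q2), $\mathcal Q$ is a polynomial in $X/\sigma$ whose coefficients converge and are polynomially bounded in $(N,S_0)$.

*The integral over $X$.* Write $X=UH^{1/2}$. Then $U$ is Haar distributed and independent of the quaternion Wishart matrix $H$. The $k$ doubled eigenvalues of $H$ have density proportional to $\prod_j\lambda_je^{-\lambda_j}\prod_{i<j}(\lambda_i-\lambda_j)^4$.

At $w=0$, $F$ equals $F_0=\prod_j(z_0^2+\lambda_j)$. The Gaussian and Laguerre forms of Selberg's integral give
$$\frac{\int_{\mathbb R^k}e^{-\sum y_j^2/2}\prod_{i<j}(y_i-y_j)^4\,dy}{\int_{\mathbb R_+^k}\prod_j\lambda_je^{-\lambda_j}\prod_{i<j}(\lambda_i-\lambda_j)^4\,d\lambda}=\frac{(2\pi)^{k/2}}{\prod_{j\le k}(2j-1)!}.$$
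So Laplace's method, with $\lambda_j=\sigma^2+\sqrt n\,y_j$, yields
$$\mathbb EF_0^m\sim\frac{\sigma^{2k}e^{kz_0^2}(n!)^k\,n^{-k(k+1)}}{\prod_{j\le k}(2j-1)!}.\tag{4.4}$$
It also shows that, under the law tilted by $F_0^m$, the matrix $K=(H-\sigma^2)/\sqrt n$ converges to the Hermitian quaternion Gaussian matrix with density proportional to $e^{-\operatorname{tr}K^2/4}$. Every exponential moment of $\|K\|$ stays bounded.

Put $A=U^*\hat wU$ and $B=\hat w^*$. By (2.4),
$$F^2=\det\big(D_0+(A\oplus B)\big),\qquad D_0=\begin{pmatrix}z_0&H^{1/2}\\-H^{1/2}&z_0\end{pmatrix},\qquad D_0^{-1}=(z_0^2+H)^{-1}D_0^*.$$
For a small fixed $c$, on $\{\|K\|\le c\sqrt n\}$ we have $D_0^{-1}=O(n^{-1/2})$. Expanding the logarithm there gives
$$\begin{aligned}m\log\frac F{F_0}={}&2z_0\operatorname{Re}\sum_iw_i-\frac\zeta2\operatorname{tr}K(A+B)-\frac{\zeta^2}4\operatorname{tr}(A^2+B^2)\\&+\frac{1-\zeta^2}2\operatorname{tr}AB+O\Big(\frac{1+\|K\|^2}{\sqrt n}\Big).\end{aligned}$$
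The error is at most $C(1+\|K\|)$, so the exponential moments justify passing to the limit. Off this set, use $|F|\le\prod_j\big(\sqrt{z_0^2+\lambda_j}+C\big)^2$. It bounds the contribution, relative to (4.4), by $e^{-c'n+C\sqrt n}$.

The matrix $A+B$ is a complex linear combination of Hermitian quaternion matrices. The limiting Gaussian average of $e^{-\zeta\operatorname{tr}K(A+B)/2}$ is therefore $e^{\zeta^2\operatorname{tr}(A+B)^2/4}$. All terms in $\zeta^2$ cancel, leaving $\frac12\operatorname{tr}AB=\sum_{i,j}w_i\bar w_j|u_{ij}|^2$. Thus, for every polynomial $\phi$,
$$e^{-2z_0\operatorname{Re}\sum w_i}\,\frac{\mathbb E[F^m\phi(X/\sigma)]}{\mathbb EF_0^m}\to\int e^{\sum w_i\bar w_j|u_{ij}|^2}\phi(U)\,dU.$$
Apply this to each monomial of $\mathcal Q$. With (2.2), (4.3) and (4.4), dominated convergence proves (4.2). For $k=1$ we have $\mathcal Q=|s|^2$, which gives $\rho_1^{\rm bulk}=1/\pi$.

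### 4.3. The pair correlation

Let $k=2$ and $\delta=w_1-w_2$, and write $N_{12}=\delta\nu$. Conjugating by a diagonal unitary matrix, we may assume $\nu\ge0$. Put
$$y=\nu^2,\qquad p=1+y,\qquad\xi=s_1,\qquad\eta=s_2-ys_1.$$
Then $S_{12}=\nu\xi$ and $\det S=\xi\eta$. With $e=(1,0)^T$ and $f=(-\nu,1)^T$, the matrices $b_i=(T_0-w_i)S^{-1}$ are
$$b_1=-\delta\eta^{-1}ff^T,\qquad b_2=\delta\xi^{-1}ee^T.$$
Write them as $b_i=\beta_i\beta_i^T$.

By (2.4), $\mathcal P_b(U)^2=\det(I+\mathbf U^*\hat b\,\mathbf U\hat b^*)$, where $\mathbf U=U\otimes I_2$. Also $\mathcal P_0(U)=1$. Multiplying $U$ on either side by $SU(2)\times SU(2)$ leaves $\mathcal P_b$ unchanged. We may thus take $u_{ij}=O_{ij}I_2$ for a real rotation $O$. The variable $\lambda=O_{12}^2$ has density $6\lambda(1-\lambda)$ on $[0,1]$.

With $Z_{ij}=O_{ij}\beta_i^T\bar\beta_j$, Sylvester's determinant identity gives
$$\mathcal P_b(U)=\det(I+Z^TZ)=1+\sum_{i,j}Z_{ij}^2+(\det Z)^2.$$
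Since $|\delta|^2=2h$, this says that
$$\mathcal Q=|\xi\eta|^4+2h|\xi\eta|^2\Big[(1-\lambda)\big(|\eta|^2+p^2|\xi|^2\big)-2\lambda y\operatorname{Re}\xi\bar\eta\Big]+4h^2(p-\lambda)^2|\xi\eta|^2.$$

Set $u=1+2y$ and $v=1-2\lambda$. The measure $e^{-\|S\|^2/2}ds$ has mass $4\pi^2/u$. Once normalized, it makes $(\xi,\eta)$ complex Gaussian with
$$\mathbb E|\xi|^2=2/u,\qquad\mathbb E|\eta|^2=2p^2/u,\qquad\mathbb E\xi\bar\eta=-2y/u.$$
Wick's formula gives
$$\mathbb E|\xi\eta|^2=2(1+u^{-2}),\qquad\mathbb E|\xi\eta|^4=8(3+2u^{-2}+3u^{-4}),$$
$$\mathbb E|\xi\eta|^2|\eta|^2=p^2\,\mathbb E|\xi\eta|^2|\xi|^2=\frac{16p^2(p^2+2y^2)}{u^3},\qquad\mathbb E|\xi\eta|^2\xi\bar\eta=-\frac{16y(2p^2+y^2)}{u^3}.$$
So the Gaussian mean of $\mathcal Q$ is
$$q(u,v)=(8+4hu)(3+2u^{-2}+3u^{-4})+(1+u^{-2})\big(16hv+2h^2(u+v)^2\big).$$

The constant in (4.2) is $1/(96\pi^5)$, the measure $dN$ becomes $\pi h\,du$, and the remaining exponent is $-h(u-v)$. Hence
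$$\pi^2\rho_2^{\rm bulk}=\frac h{32}\int_{-1}^1\int_1^\infty(1-v^2)\,e^{-h(u-v)}\,q(u,v)\,\frac{du}u\,dv.$$
Integration by parts gives $\int_1^\infty e^{-hu}q(u,v)\,du/u=A_0+A_1v+A_2v^2$, where
$$\begin{aligned}A_0&=(28+4h-h^2+h^3)e^{-h}+(24+2h^2-h^4)E_1(h),\\A_1&=(12h-4h^2)e^{-h}+(16h+4h^3)E_1(h),\\A_2&=(h^2-h^3)e^{-h}+(2h^2+h^4)E_1(h).\end{aligned}$$
Let $j(h)=\int_{-1}^1(1-v^2)e^{hv}\,dv=4(h\cosh h-\sinh h)/h^3$. Then
$$\pi^2\rho_2^{\rm bulk}=\frac h{32}\big(A_0j+A_1j'+A_2j''\big).$$
The terms of $j,j',j''$ that carry $e^h$, and those that carry $e^{-h}$, contribute respectively
$$\tfrac14\big[3-h^{-2}+(h+1)e^hE_1(h)\big]\quad\text{and}\quad\tfrac14\big[(h^{-2}+2h^{-1}-1)e^{-2h}+(h-1)e^{-h}E_1(h)\big].$$
Their sum is (1.4), and Theorem 1.4 is proved. ∎

## 5. Checks and open questions

The constants above can be tested in ways that the proofs do not use. The right side of (1.4) tends to one at infinity, and direct integration gives the screening rule
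$$\frac1\pi\int_{\mathbb C}\big(\pi^2\rho_2^{\rm bulk}(0,w)-1\big)\,dw=-1.$$
For $k=1$ and $t=2\operatorname{Re}w$, formula (4.1) reads
$$\rho_1^{\rm edge}=\frac1{4\pi\sqrt{2\pi}}\int_0^\infty\!\!\int_0^\infty uy(u+y)\,e^{tu/2-u^2/4-(y+t)^2/2}\,du\,dy.$$
This tends to the bulk value $1/\pi$ as $t\to-\infty$. As $t\to+\infty$ it is asymptotic to $e^{-t^2/4}/(2\sqrt2\,\pi)$, in agreement with (1.2).

Three questions are not settled here. First, our results concern Gaussian entries. We expect them to hold for complex symmetric matrices with independent entries that have the same first two moments and light tails.

Second, Theorem 1.4 gives convergence of correlation functions. To conclude that the bulk and edge point processes converge in law, one would also need to show that the limiting correlations determine a unique process.

Third, in class AII† every eigenvalue is double, so the count of invariant subspaces in Proposition 2.1 has to be modified.
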